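\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\sA}{\mathsf A}
\newcommand{\sC}{\mathsf C}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diag}{diag}

\title{Analytic subordination for Brown measures of free sums and products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Brown measure of the sum of two $*$-free nonscalar operators with arbitrary $*$-distributions. Apart from two explicit families of pairs, it consists of finitely many atoms and a real analytic density on an open set. Both the set and the density are determined by an equation for two positive $2\times2$ matrices. We prove a similar result for products, find the masses of the atoms for normal summands, and give explicit formulas for $x+iy$ with $x,y$ free and self-adjoint.
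\end{abstract}

\maketitle

\section{Introduction}

Belinschi showed in \cite{Bel} that the distribution of the sum of two free nonscalar self-adjoint variables has no singular continuous part. Its atoms had been found by Bercovici and Voiculescu \cite{BV}. For operators which are not normal, the place of the distribution is taken by the Brown measure \cite{Br}, and the problem of describing it for a sum or a product of two $*$-free operators goes back to Haagerup and Larsen \cite{HL} and to Biane and Lehner \cite{BL}. The algorithm of \cite{BSS} computes a regularization of this measure, but the limit has been identified only for special summands. One of them is required to be an imaginary multiple of a semicircular element \cite{HH}, an elliptic or triangular elliptic element \cite{Zh,BYZ}, or an $R$-diagonal element, or else both are required to have two-point spectra \cite{BL,Zhou1}. The result closest to ours is that of Bercovici, Kitagawa and Zhong \cite{BKZ}, who find the Lebesgue decomposition when one summand is $R$-diagonal (see also \cite{CKMYZ} for polynomials in circular elements). For $x+iy$, with $x,y$ free and self-adjoint, there is a nonrigorous method due to Jarosz and Nowak \cite{JN}, examined further in \cite{Zhou2}. Lehner, Nica, Szpojankowski and Zhong \cite{LNSZ} treat the case of a free Poisson $y$, under an assumption on the support of $x$. They conjecture that the boundary of their domain carries no mass, and leave the positivity of the density open.

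In this paper we remove the assumptions on the summands. Outside two families of pairs, for which the Brown measure lives on a curve, the Brown measure of a sum of two $*$-free nonscalar operators consists of finitely many atoms and of a real analytic density on an open set. The density has at most two zeros, and the boundary of the set carries nothing but atoms. The same proof applies to products (see Theorem \ref{Main}, its corollaries, and Proposition \ref{xy}). We locate the possible atoms in all cases, but we compute their masses only for sums of normal operators.

The method is related to the work of Belinschi, Bercovici, Gu and Skoufranis on bi-free convolution \cite{BBGS}. They place a pair of variables in a $2\times2$ matrix and evaluate the matrix-valued subordination relations of \cite{V,BMS} on upper triangular matrices. The corner entry is the expectation of a product of two resolvents. Its reciprocal is additive, up to a correction \cite[Equation (4)]{BBGS}, and it satisfies a Schwarz--Pick inequality \cite[Proposition 3.5]{BBGS}. We apply matrix-valued subordination after writing $z-a-b$, or $z-ab$, as a Schur complement in a $2\times2$ matrix with free columns. A similar addition formula then computes the density, and the cases of equality in a Schwarz--Pick inequality account for all singular mass.

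Section \ref{back} contains the background and introduces the transforms. In Section \ref{sec:main} we prove the subordination formula for Brown measures and derive the Lebesgue decomposition from it. Section \ref{sec:xy} deals with $x+iy$, and Section \ref{neg} shows that the exceptions cannot be removed.

\section{Notation and background}\label{back}

\subsection{Affiliated operators and Brown measures}
Let $(\cA,\tau)$ be a von Neumann algebra with a faithful normal tracial state, and let $L^2=L^2(\cA,\tau)$. The operators affiliated with $\cA$ form a $*$-algebra in which every injective element is invertible. The algebraic operations, including inversion, are continuous for convergence in measure. A sequence which is bounded in $L^2$ and converges in measure also converges weakly in $L^2$. We write $\ker x$ for the kernel projection of $x$, and $\rk x=1-\tau(\ker x)$. The trace is applied entrywise to columns, and its entrywise application to $M_2(\cA)$ is denoted by $E$. On matrices, inner products and the norm $\|\cdot\|_2$ come from $\Tr\otimes\tau$.

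The affiliated operators $T$ with $\tau(\log^+|T|)<\infty$ form an algebra $\mathrm{Log}^+(\tau)$, on which the Fuglede--Kadison determinant $\exp\tau(\log|T|)$ is multiplicative. The Brown measure of such a $T$ is the probability measure $\mu_T$ satisfying
$$
\tau(\log|z-T|)=\int_\CC\log|z-s|\,{\rm d}\mu_T(s),\quad z\in\CC.
$$
It is the spectral distribution when $T$ is normal, and $\mu_T(\{z\})\ge\tau(\ker(z-T))$ in general. We refer to \cite{Br,HS} for these facts.

The Cauchy transform $g_T(z)=\int(z-s)^{-1}{\rm d}\mu_T(s)$ is locally integrable. In the sense of distributions, $g_T=2\partial_z\tau(\log|z-T|)$ and $\bar\partial g_T=\pi\mu_T$. Let $B(z,r)$ be the disk of center $z$ and radius $r$. Testing against a smooth cutoff function gives, for every holomorphic polynomial $p$,
\begin{equation}\label{cutoff}
\mu_T(B(z,r))\le\frac{\rm const}{r}\int_{B(z,2r)}|g_T-p|\,{\rm d}A,
\end{equation}
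where ${\rm d}A$ is area measure. Also, for almost every $r$, the average of $(\zeta-z)g_T(\zeta)$ over the circle $|\zeta-z|=r$ equals $\mu_T(B(z,r))$.

\subsection{Matrix-valued subordination}
Suppose that $X_1,X_2\in M_2(\cA)$ are self-adjoint and that the entries of $X_1$ are $*$-free from those of $X_2$. Then $X_1$ and $X_2$ are free over $M_2(\CC)$. Let $E_j$ be the trace-preserving conditional expectation onto the von Neumann algebra generated by $M_2(\CC)$ and $X_j$. Voiculescu's theorem \cite[Theorem 3.8]{V} states that for each $v\in M_2(\CC)$ with $\Im v>0$ there are $\omega_1,\omega_2\in M_2(\CC)$ such that
\begin{equation}\label{subord}
E_j\left[(v+X_1+X_2)^{-1}\right]=(\omega_j+X_j)^{-1},\quad j=1,2.
\end{equation}
If $X_1,X_2\ge0$, we may let $v$ tend to a number $\varepsilon>0$, since the limit of the left-hand side is invertible. This limit is at most $(\varepsilon+X_j)^{-1}$, so \eqref{subord} holds at $v=\varepsilon$ with $\omega_j\ge\varepsilon$. Put $G=E[(\varepsilon+X_1+X_2)^{-1}]$. Applying $E$ to $(\varepsilon+X_1+X_2)(\varepsilon+X_1+X_2)^{-1}=1$, we find
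\begin{equation}\label{sum}
G=E\left[(\omega_j+X_j)^{-1}\right],\qquad\omega_1+\omega_2=\varepsilon+G^{-1}.
\end{equation}

\subsection{Columns and their analytic transforms}
By a {\em column} we mean an element $\alpha\in M_{2\times1}(\cA)$ with linearly independent entries and such that $\alpha^*\alpha$ is invertible in $\cA$. For a positive definite $S\in M_2(\CC)$, define
$$
R(S)=\alpha(\alpha^*S\alpha)^{-1}\alpha^*,\qquad\Gamma(S)=E[R(S)],\qquad K(S)=\Gamma(S)^{-1}-S.
$$
We have $\Gamma(S)>0$ by the independence of the entries, and $\Tr(\Gamma(S)S)=1$ by traciality. Thus $\Gamma(S)S$ and $1-\Gamma(S)S$ have the same two eigenvalues, so that
\begin{equation}\label{det}
K(S)>0,\qquad\det K(S)=\det S.
\end{equation}
The map $f\mapsto\tau(\alpha f)$ sends $L^2$ onto $\CC^2$, and for $\xi\in\CC^2$,
\begin{equation}\label{min}
\langle K(S)\xi,\xi\rangle=\min\left\{\|S^{1/2}(\alpha f-\xi)\|_2^2\colon f\in L^2,\ \tau(\alpha f)=\xi\right\}.
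\end{equation}
Indeed, the quantity to be minimized is $\|S^{1/2}\alpha f\|_2^2-\langle S\xi,\xi\rangle$, and by orthogonality the minimum is attained at $\alpha f=R(S)\Gamma(S)^{-1}\xi$. We denote by $\widehat\Gamma$ and $\widehat K$ the transforms obtained on replacing $\alpha^*S\alpha$ by $1+\alpha^*S\alpha$. Formula \eqref{min} holds for $\widehat K$ if $\|f\|_2^2$ is added to the quantity to be minimized. In particular, $\widehat K(S)>0$.

Following \cite{BBGS}, we evaluate these transforms on upper triangular matrices, with $\alpha\oplus\alpha$ in place of $\alpha$. This gives
\begin{equation}\label{upper}
K\left(\begin{bmatrix}S&\zeta\\0&S'\end{bmatrix}\right)=
\begin{bmatrix}K(S)&\Gamma(S)^{-1}E[R(S)\zeta R(S')]\Gamma(S')^{-1}-\zeta\\0&K(S')\end{bmatrix}.
\end{equation}
For $\zeta=S-S'$ the corner equals $K(S)-K(S')$, because $R(S)(S-S')R(S')=R(S')-R(S)$. Hence for $S'=S$ it is the derivative of $K$ at $S$ in the direction $\zeta$.

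\subsection{Linearization and the exceptional sets}\label{lin}
For the rest of the paper, $a,b\in\mathrm{Log}^+(\tau)$ are $*$-free and neither is a scalar. We consider either $T=a+b$ and $z\in D=\CC$, or $T=ab$ and $z\in D=\CC\setminus\{0\}$. Define $\alpha_1=\begin{bmatrix}a\\1\end{bmatrix}(1+a^*a)^{-1/2}$ and, in the two cases respectively,
$$
\alpha_2(z)=\begin{bmatrix}z-b\\1\end{bmatrix}(1+b^*b)^{-1/2},\qquad
\alpha_2(z)=\begin{bmatrix}z\\b\end{bmatrix}(1+b^*b)^{-1/2}.
$$
The transforms of these columns are denoted by $R_j,\Gamma_j,K_j$. The factors on the right make the columns bounded, and they cancel in $R_j$. We have
\begin{equation}\label{N}
\alpha_2(z+h)=(1+hN)\alpha_2(z),
\end{equation}
where $N=e_{12}$ for the sum and $N=z^{-1}e_{11}$ for the product. Remove the right factors from the matrix $[\alpha_1\ \alpha_2]$ and subtract $a$ times the second row from the first. The first row becomes $(0,z-T)$, and therefore
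\begin{equation}\label{FK}
(\Tr\otimes\tau)\log(\alpha_1\alpha_1^*+\alpha_2\alpha_2^*)=2\tau(\log|z-T|)+{\rm const}.
\end{equation}

Two subsets of $D$ will be set aside. The first is
$$
\sA=\{z\in D\colon\rk(\ell\alpha_1)+\rk(\ell\alpha_2(z))\le1\text{ for some nonzero }\ell\in M_{1\times2}(\CC)\}.
$$
Both ranks are positive, so such a row $\ell$ is a multiple of some $(1,-s)$. Thus $\sA$ consists of the points $s+t$ (respectively, $st\ne0$) for which
$$
\tau(\ker(a-s))+\tau(\ker(b-t))\ge1.
$$
This set is finite. Indeed, the traces of the eigenprojections of an operator add up to at most one. One of the two terms above lies in $[1/2,1)$, which leaves finitely many choices for it, and the other is then bounded away from zero.

The second set is
$$
\sC=\{z\in D\colon\alpha_1^*H\alpha_1=\alpha_2(z)^*H\alpha_2(z)=0\text{ for some nonzero }H\in M_2(\CC)\}.
$$
It is closed in $D$, and $H$ can be taken self-adjoint. The first equation then reads $H_{11}a^*a+H_{12}a^*+H_{21}a+H_{22}=0$, which says that $a$ is an affine function of a unitary or of a self-adjoint operator. Thus $z\in\sC$ precisely when $a$ and $b$ are normal and a single circle of the Riemann sphere contains both $\spec a$ and $z-\spec b$ (respectively, $z/\spec b$).

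For the sum, $\sC$ has at most two points, except in the following cases:
\begin{enumerate}
\item[(E1)] $a$ and $b$ are normal, with spectra contained in parallel lines;
\item[(E2)] $a$ and $b$ are normal, and each has a two-point spectrum.
\end{enumerate}
To see this, suppose that $\sC\neq\varnothing$ and that (E2) fails. By symmetry we may assume that $\spec a$ has at least three points, so it lies on a unique circle or line $\Lambda$. If $\Lambda$ is a line, (E1) holds. Otherwise $\sC\subseteq(\Lambda+t_1)\cap(\Lambda+t_2)$ for two distinct points $t_1,t_2\in\spec b$.

We denote by $U$ the open set $D\setminus(\sA\cup\sC)$.

\section{Subordination for Brown measures}\label{sec:main}

We begin by describing the limits of the subordination relations as $\varepsilon\to0$. A nonzero pair $(S_1,S_2)$ of positive semidefinite matrices in $M_2(\CC)$ is called {\em admissible at} $z\in D$ if
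\begin{equation}\label{adm}
\langle S_{3-j}\xi,\xi\rangle\le\|S_j^{1/2}(\alpha_jf-\xi)\|_2^2\quad\text{for }f\in L^2,\ \xi=\tau(\alpha_jf),\ j=1,2.
\end{equation}
These inequalities are linear in $(S_1,S_2)$ and are preserved under limits in $(z,S_1,S_2)$. They force both $S_1$ and $S_2$ to be nonzero. When $S_1+S_2$ is invertible, we put
$$
\gamma(z,S_1,S_2)=\Tr\left(N(S_1+S_2)^{-1}S_2\right).
$$
A {\em change of coordinates} replaces $\alpha_j$, $S_j$, $N$ by $V\alpha_j$, $(V^*)^{-1}S_jV^{-1}$, $VNV^{-1}$ for a fixed $V\in GL_2(\CC)$. It does not affect $\sA$, $\sC$, $\gamma$ or admissibility.

\begin{lemma}\label{types}
An admissible pair is of one of the following three types.
\begin{enumerate}
\item[(a)] The matrices $S_1,S_2$ are positive definite, and
\begin{equation}\label{fix}
\Gamma_1(S_1)=\Gamma_2(S_2)=(S_1+S_2)^{-1}.
\end{equation}
\item[(b)] We have $S_j=\ell_j^*\ell_j$ for linearly independent rows $\ell_1,\ell_2$. The operators $\ell_j\alpha_j$ are injective, and $v_j=(\ell_{3-j}\alpha_j)(\ell_j\alpha_j)^{-1}$ satisfies $\|v_j\|_2\le1$ and $\tau(v_j)=0$ for $j=1,2$.
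\item[(c)] Both matrices are multiples of $\ell^*\ell$, where $\rk(\ell\alpha_1)+\rk(\ell\alpha_2)\le1$. In particular, $z\in\sA$.
\end{enumerate}
Conversely, every pair as in {\rm(a)} or {\rm(b)} is admissible.
\end{lemma}

\begin{proof}
By \eqref{min}, $S_{3-j}\le K_j(S_j+\delta)$ for all $\delta>0$, so \eqref{det} gives $\det S_1=\det S_2$. If this number is positive, then $S_{3-j}\le K_j(S_j)$ with equal determinants. Hence $S_{3-j}=K_j(S_j)$, which is \eqref{fix}. Otherwise $S_j=\ell_j^*\ell_j$, and \eqref{adm} becomes
\begin{equation}\label{Bessel}
|\tau(\ell_1\alpha_jf)|^2+|\tau(\ell_2\alpha_jf)|^2\le\|\ell_j\alpha_jf\|_2^2.
\end{equation}
If $\ell_2=k\ell_1$, let $\ell_j\alpha_jf$ tend to the range projection of $\ell_j\alpha_j$. We obtain $\rk(\ell_1\alpha_1)\le(1+|k|^2)^{-1}$ and $\rk(\ell_1\alpha_2)\le(1+|k|^{-2})^{-1}$, which gives (c).

Suppose that the rows are independent, and write $x=\ell_j\alpha_j$, $y=\ell_{3-j}\alpha_j$, $p=\ker x$. The choice $f=py^*$ shows that $yp=0$. Thus $\alpha_jp=0$, and so $p=0$. The functional $xf\mapsto\tau(yf)$ has norm at most one, so $v_j=yx^{-1}$ lies in the unit ball of $L^2$. Letting $xf\to1$ in \eqref{Bessel} gives $\tau(v_j)=0$.

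The converse follows from \eqref{min} for type (a) and from Bessel's inequality for type (b).
\end{proof}

For type (b), if $L$ is the matrix with rows $\ell_1,\ell_2$, then
\begin{equation}\label{idem}
(S_1+S_2)^{-1}S_2=L^{-1}e_{22}L.
\end{equation}
This matrix is unchanged when $S_1$ and $S_2$ are rescaled separately.

To connect admissible pairs with $\mu_T$, define
$$
g_\varepsilon(z)=\partial_z(\Tr\otimes\tau)\log(\varepsilon+\alpha_1\alpha_1^*+\alpha_2\alpha_2^*).
$$
By \eqref{FK} and monotone convergence, $g_\varepsilon\to g_T$ as distributions on $D$.

\begin{lemma}\label{limit}
Let $z_n\to z\in D\setminus\sA$ and $\varepsilon_n\downarrow0$. There is a pair $(S_1,S_2)$, admissible at $z$, such that $g_{\varepsilon_n}(z_n)\to\gamma(z,S_1,S_2)$ along a subsequence.
\end{lemma}

\begin{proof}
We omit the index $n$. Apply \eqref{subord} and \eqref{sum} to $X_j=\alpha_j\alpha_j^*$, and put $W_j=\omega_j^{-1}$, $\widehat\Gamma_j=\widehat\Gamma_j(W_j)$, $\widehat K_j=\widehat K_j(W_j)$. We have
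$$
(\omega_j+\alpha_j\alpha_j^*)^{-1}=W_j-W_j\alpha_j(1+\alpha_j^*W_j\alpha_j)^{-1}\alpha_j^*W_j.
$$
Thus $G=W_j-W_j\widehat\Gamma_jW_j$, that is, $G^{-1}=\omega_j+\widehat K_j^{-1}$. By \eqref{sum}, $\omega_{3-j}=\varepsilon+\widehat K_j^{-1}$, and so $W_{3-j}\le\widehat K_j$. By \eqref{N} and \eqref{subord},
\begin{equation}\label{geps}
g_\varepsilon=(\Tr\otimes\tau)\left(NX_2(\omega_2+X_2)^{-1}\right)=\Tr\left(N(\widehat K_2+W_2)^{-1}W_2\right).
\end{equation}

Let $\lambda=\Tr(W_1+W_2)$. Taking the trace in $(\omega_1+\omega_2)G=\varepsilon G+1$ and using $G\le W_1$ yields
$$
\varepsilon\lambda\ge\varepsilon\Tr G=\sum_{j=1}^2\tau\left((1+\alpha_j^*W_j\alpha_j)^{-1}\right)\ge\frac1{1+\lambda\|\alpha_1\|^2}.
$$
Hence $\lambda\to\infty$. By the version of \eqref{min} for $\widehat K$, the matrices $\widehat K_2/\lambda$ are bounded. Pass to a subsequence along which $W_j/\lambda\to S_j$ and $\widehat K_2/\lambda\to S_1'\ge S_1$.

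The term $\|f\|_2^2$ in the formula for $\widehat K_j$ disappears after division by $\lambda$. Thus $(S_1,S_2)$ is admissible, and \eqref{adm} for $j=2$ also holds with $S_1'$ in place of $S_1$. As in the preceding proof, $\det S_1'\le\det S_2=\det S_1$. Therefore $S_1'=S_1$ for type (a), and $S_1'$ is a positive multiple of $S_1$ for type (b). In both cases \eqref{geps} converges to $\gamma(z,S_1,S_2)$.
\end{proof}

We next examine the corner of \eqref{upper} at a pair of type (a). Choose coordinates in which $S_1+S_2=1$, and write $R_j=R_j(S_j)$. Then $E[R_j]=1$ and $\Tr S_j=1$, so $S_1S_2$ is the scalar $d=\det S_1$. The operator $\Pi_j=S_j^{1/2}R_jS_j^{1/2}$ is the range projection of $S_j^{1/2}\alpha_j$, and $E[\Pi_j]=S_j$. Put
$$
Y_j=d^{-1/2}(\Pi_j-S_j),\qquad\Phi_j(x)=E[Y_jxY_j],\quad x\in M_2(\CC).
$$
By \eqref{upper}, the derivative of $K_j$ at $S_j$ is
\begin{equation}\label{der}
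\zeta=S_j^{1/2}xS_j^{1/2}\longmapsto E[R_j\zeta R_j]-\zeta=S_{3-j}^{1/2}\Phi_j(x)S_{3-j}^{1/2}.
\end{equation}
The map $\Phi_j$ is self-adjoint, commutes with the involution, and satisfies $\Phi_j(1)=1$. It therefore preserves the space $\mathfrak{sl}_2$ of traceless matrices. Moreover,
\begin{equation}\label{Schwarz}
\|xY_j-\sigma Y_jx\|_2^2=2\|x\|_2^2-2\sigma\langle\Phi_j(x),x\rangle,\quad\sigma=\pm1,
\end{equation}
so $-1\le\Phi_j\le1$. This is the Schwarz--Pick inequality for $K_j$. The next lemma identifies the points at which equality can hold for both columns.

\begin{lemma}\label{stable}
If $z\in U$, then $1-\Phi_2\Phi_1$ is invertible on $\mathfrak{sl}_2$.
\end{lemma}

\begin{proof}
Otherwise there are nonzero self-adjoint $x_1,x_2\in\mathfrak{sl}_2$ with $\Phi_1x_1=x_2$ and $\Phi_2x_2=x_1$. Since the $\Phi_j$ are self-adjoint contractions, $\|x_1\|_2=\|x_2\|_2$ and each $\Phi_j$ interchanges $x_1$ and $x_2$. For a suitable sign $\sigma$, the matrix $x=x_1+\sigma x_2$ is nonzero, and $\Phi_1x=\Phi_2x=\sigma x$. By \eqref{Schwarz},
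\begin{equation}\label{comm}
x\Pi_j-\sigma\Pi_jx=xS_j-\sigma S_jx.
\end{equation}
Compressing by $\Pi_j$ gives $\Pi_j(xS_{3-j}-\sigma S_{3-j}x)\Pi_j=0$. Since $S_1^{1/2}S_2^{1/2}$ is a scalar, this says that $\alpha_j^*H\alpha_j=0$ for both $j$, where
$$
H=S_1^{1/2}xS_2^{1/2}-\sigma S_2^{1/2}xS_1^{1/2}.
$$
As $z\notin\sC$, we have $H=0$, so $xS_j=\sigma S_jx$ for both $j$. Adding these two equalities shows that $\sigma=1$. By \eqref{comm}, $x$ commutes with $S_j$ and with $\Pi_j$.

The eigenvalues of $x$ are distinct, so $S_j$ and $\Pi_j$ are diagonal in an orthonormal eigenbasis $e_1,e_2$ of $x$. It follows that $\rk(e_1^*\alpha_j)\le\tau((\Pi_j)_{11})=(S_j)_{11}$. These two bounds add up to one, contrary to $z\notin\sA$.
\end{proof}

Denote by $\Omega$ the set of $z\in U$ for which \eqref{fix} has a positive definite solution. The following statement plays the part that uniqueness and continuity of Denjoy--Wolff points play in the scalar theory \cite{BB,BBH} and in \cite{BKZ}.

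\begin{prop}\label{Cauchy}
At each $z\in U$ there is an admissible pair, and each of its two matrices is unique up to a positive factor. The function
$$
g(z)=\Tr\left(N(S_1+S_2)^{-1}S_2\right)
$$
is well defined and continuous on $U$, and equals $g_T$ almost everywhere on $U$. The set $\Omega$ is open, and $g$ is real analytic on $\Omega$.
\end{prop}

\begin{proof}
Existence follows from Lemma \ref{limit}. Pairs of type (a) correspond to fixed points $S_1$ of $K_2\circ K_1$. By \eqref{det}, this map preserves the manifold $\{S>0\colon\det S=d\}$, whose tangent vectors at $S_1$ are $S_1^{1/2}xS_1^{1/2}$ with $x=x^*\in\mathfrak{sl}_2$. By \eqref{der}, Lemma \ref{stable} and the implicit function theorem, each fixed point is isolated in this manifold and continues real analytically to nearby $z$.

Suppose that two pairs admissible at $z$ have first components which are not proportional. Their proper convex combinations are of type (a). After normalization of the determinant they give a curve of fixed points, which is impossible. The same argument applies to the second components. For type (a) the two factors of proportionality are equal, since $\det S_1=\det S_2$. For type (b) we have \eqref{idem}. Thus $g$ is well defined.

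Lemma \ref{limit} now shows that $g_{\varepsilon_n}(z_n)\to g(z)$ whenever $z_n\to z\in U$ and $\varepsilon_n\to0$. Hence $g$ is continuous and $g_\varepsilon\to g$ locally uniformly on $U$.
\end{proof}

The density of $\mu_T$ on $\Omega$ is therefore $\rho=\pi^{-1}\bar\partial g$. To compute it at a point $z$, we again take $S_1+S_2=1$ and define
$$
Q_j=S_j^{1/2}(1-\Pi_j)S_j^{1/2},\qquad\cG_j(X)=E[R_jXQ_j],\quad X\in\mathfrak{sl}_2.
$$

\begin{prop}\label{density}
Let $N_0=N^*-\frac12\Tr N^*$. Then
\begin{equation}\label{rho}
\rho(z)=\frac1\pi\langle\cG N_0,N_0\rangle,\qquad\cG=\cG_1\left(\cG_1+\cG_2-d^{-1}\cG_2\cG_1\right)^{-1}\cG_2.
\end{equation}
We have $\rho>0$ on $\Omega$, unless both $a$ and $b$ satisfy quadratic equations, in which case $\rho$ has at most two zeros.
\end{prop}

When $\cG_1$ and $\cG_2$ are invertible, \eqref{rho} reads $\cG_1^{-1}+\cG_2^{-1}=d^{-1}+\cG^{-1}$, with $d=E[R_j]E[Q_j]$. This is a matrix-valued form of \cite[Equation (4)]{BBGS}.

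\begin{proof}
The map $J(X)=S_1^{-1/2}XS_1^{1/2}=S_2^{1/2}XS_2^{-1/2}$ is a positive definite operator on the Hilbert space $M_2(\CC)$. Put $\Psi_1=J\Phi_1J$ and $\Psi_2=J^{-1}\Phi_2J^{-1}$. These operators are self-adjoint and fix $1$, and \eqref{der} sends $XS_j$ to $\Psi_j(X)S_{3-j}$. Since $S_{3-j}^{-1}=S_j/d$ and $d+S_j^2=S_j$,
$$
X-\Psi_j(X)=d^{-1}\left(XS_j-E[R_jXS_jR_jS_j]\right)=d^{-1}E[R_jXQ_j].
$$
Thus, on $\mathfrak{sl}_2$, the operator $L_j=1-\Psi_j$ equals $\cG_j/d$. It is positive semidefinite because $R_j,Q_j\ge0$. By Lemma \ref{stable}, $1-\Psi_2\Psi_1=J^{-1}(1-\Phi_2\Phi_1)J$ is invertible on $\mathfrak{sl}_2$.

Let $M=1+hN$. By \eqref{N}, the solution at $z+h$ satisfies $S_2=K_1(S_1)$ and $M^*S_1M=K_2(M^*S_2M)$, where $K_2$ is the transform of $\alpha_2(z)$. Write $\bar\partial S_j=X_jS_j$ at $h=0$. Differentiation gives $X_2=\Psi_1X_1$ and $X_1+N^*=\Psi_2(X_2+N^*)$, whence
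$$
(1-\Psi_2\Psi_1)X_1=-L_2N_0.
$$
On the other hand,
$$
\bar\partial g=\Tr\left(N(X_2S_2S_1-X_1S_1S_2)\right)=d\langle X_2-X_1,N^*\rangle=-d\langle(1-\Psi_1)X_1,N_0\rangle.
$$
Both formulas involve only the traceless part of $X_1$. They prove \eqref{rho}, with $\cG=dL_1(1-\Psi_2\Psi_1)^{-1}L_2$.

For $0<r<1$, put $L_{j,r}=1-r\Psi_j$. Since $L_j\ge0$ and $\Phi_j\ge-1$, we have $0<L_{1,r}<1+J^2$ and $0<L_{2,r}<1+J^{-2}$. Therefore
$$
L_{1,r}^{-1}+L_{2,r}^{-1}-1>(1+J^2)^{-1}+(1+J^{-2})^{-1}-1=0.
$$
The inverse of the left-hand side is $L_{1,r}(1-r^2\Psi_2\Psi_1)^{-1}L_{2,r}$. Letting $r\to1$ shows that $\cG\ge0$.

Suppose that $\rho(z)=0$, so that $\cG N_0=0$. The matrix $X=(1-\Psi_2\Psi_1)^{-1}L_2N_0$ then satisfies $L_1X=0$, and consequently $L_2(N_0-X)=0$. If $L_jZ=0$ for a matrix $Z$, then $Q_j^{1/2}Z^*R_j^{1/2}=0$, so $Z^*\alpha_j\in\alpha_j\cA$. We conclude that $N=W_1+W_2$ for scalar matrices $W_j$ with $W_j\alpha_j\in\alpha_j\cA$. This remains true in the original coordinates, to which we now return.

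Write $W_1=(w_{ik})$ and
$$
p(s)=w_{21}s^2+(w_{22}-w_{11})s-w_{12}=p_2s^2+p_1s+p_0.
$$
The condition on $W_1$ gives $p(a)=0$. The condition on $W_2=N-W_1$ gives
$$
p(z-b)+1=0\quad\text{or}\quad p_0b^2+(p_1z+1)b+p_2z^2=0,
$$
for the sum and the product respectively. Hence $p\ne0$. As $a$ and $b$ are not scalars, their equations have degree exactly two, so they are multiples of the minimal polynomials. Let $s_1,s_2$ and $t_1,t_2$ be the roots of these. Comparing coefficients yields $2z=s_1+s_2+t_1+t_2$ for the sum, and $z^2=s_1s_2t_1t_2$ for the product.
\end{proof}

It remains to study $U\setminus\Omega$. Here we need to compare two different points, one of which has rank one. The Schwarz--Pick inequality is then replaced by an inequality of Julia type, which we derive directly, with a remainder term.

\begin{prop}\label{Julia}
Let $z\in U\setminus\Omega$. Then $g(z+h)-g(z)=O(|h|)$ as $h\to0$. Moreover, there is $c\in\CC$ such that $g(z+h)-g(z)=ch+o(|h|)$ as $h\to0$ with $z+h\notin\Omega$.
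\end{prop}

\begin{proof}
Choose coordinates in which $(e_{11},e_{22})$ is admissible at $z$. By Lemma \ref{types},
$$
\alpha_1=\begin{bmatrix}1\\v_1\end{bmatrix}x_1,\qquad\alpha_2(z)=\begin{bmatrix}v_2\\1\end{bmatrix}x_2,
$$
with $x_j$ injective, $\tau(v_j)=0$ and $\|v_j\|_2\le1$. We first claim that the system
\begin{equation}\label{rigid}
\beta_0(v_1v_1^*-1)+\beta_1v_1^*=\beta_2v_1,\qquad\beta_0(v_2v_2^*-1)+\beta_2v_2^*=\beta_1v_2
\end{equation}
has no nonzero solution $(\beta_0,\beta_1,\beta_2)\in\mathbb R\times\CC^2$. If $\beta_0\ne0$, the real parts of these equations show that each $v_j$ is an affine function of a unitary. So in all cases $v_jv_j^*$ may be replaced by $v_j^*v_j$. Then \eqref{rigid} says that $\alpha_j^*H\alpha_j=0$ for $H=\begin{bmatrix}-\beta_0&-\beta_2\\\beta_1&\beta_0\end{bmatrix}$, and $H=0$ because $z\notin\sC$.

Let $(S_1,S_2)$ be admissible at $z+h$, with $\Tr(S_1+S_2)=1$. By Proposition \ref{Cauchy}, every limit point as $h\to0$ is a pair of positive multiples of $e_{11}$ and $e_{22}$. Thus we can write
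\begin{align*}
\langle S_1\xi,\xi\rangle&=c_1\left(|\xi_1+\delta_1\xi_2|^2+n_1|\xi_2|^2\right),\\
\langle S_2\xi,\xi\rangle&=c_2\left(|\xi_2+\delta_2\xi_1|^2+n_2|\xi_1|^2\right).
\end{align*}
Here $\delta_j\to0$, $0\le n_j\to0$, the $c_j$ stay in a compact subset of $(0,\infty)$, and $c_1^2n_1=c_2^2n_2$. Put $M=1+hN$. A tilde marks the corresponding parameters of $\widetilde S_j=M^*S_jM$. By \eqref{N}, the pair $(\widetilde S_1,\widetilde S_2)$ is related to $\alpha_2(z)$ as $(S_1,S_2)$ is to $\alpha_2(z+h)$.

{\em Approach from outside $\Omega$.} In this case $n_j=0$. Write $(1,\delta_1)M=k_1(1,\tilde\delta_1)$ and $(\delta_2,1)M=k_2(\tilde\delta_2,1)$. Then
\begin{equation}\label{tilde}
\begin{gathered}
k_j=1+hN_{jj}+o(|h|),\\
\tilde\delta_1=\delta_1+hN_{12}+o(|h|),\qquad\tilde\delta_2=\delta_2+hN_{21}+o(|h|).
\end{gathered}
\end{equation}
By Lemma \ref{types}, the operators
$$
v_1'=(v_1+\delta_2)(1+\delta_1v_1)^{-1},\qquad v_2'=(v_2+\tilde\delta_1)(1+\tilde\delta_2v_2)^{-1}
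$$
are centered and bounded in $L^2$. They converge to $v_1,v_2$ in measure, hence weakly, and they satisfy
\begin{equation}\label{two}
v_1'-v_1=\delta_2-\delta_1v_1'v_1,\qquad v_2'-v_2=\tilde\delta_1-\tilde\delta_2v_2'v_2.
\end{equation}
Taking traces gives $\delta_2=(\theta_1+o(1))\delta_1$ and $\tilde\delta_1=(\theta_2+o(1))\tilde\delta_2$, where $\theta_j=\tau(v_j^2)$.

If $\theta_1\theta_2=1$, equality in the Cauchy--Schwarz inequality gives $v_j=\theta_jv_j^*$, and then $(0,\theta_1,1)$ solves \eqref{rigid}. Thus $\theta_1\theta_2\ne1$, and \eqref{tilde} yields
\begin{equation}\label{quot}
\frac{\delta_1}h\to\frac{\theta_2N_{21}-N_{12}}{1-\theta_1\theta_2},\qquad
\frac{\delta_2}h\to\theta_1\frac{\theta_2N_{21}-N_{12}}{1-\theta_1\theta_2}.
\end{equation}
By \eqref{idem}, $g(z+h)$ is a holomorphic function of $(h,\delta_1,\delta_2)$. This proves the second assertion.

{\em Approach from inside $\Omega$.} Suppose that $|g(z+h)-g(z)|/|h|\to\infty$ along a sequence with $z+h\in\Omega$. Pass to a subsequence along which $(S_1,S_2)$ converges, and choose the coordinates anew so that its limit is $(e_{11},e_{22})$. Then $c_j\to1$ and $\tilde c_j\to1$. Put $m=|\delta_1|+|\delta_2|+n_1$. Since $g(z+h)-g(z)=O(m+|h|)$, we have $h=o(m)$.

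Let $r=c_2/c_1$. The minimizer in \eqref{min} for $\xi=e_2$ defines centered elements $\varphi,\psi,u,y$ of $\cA$ by
$$
\begin{bmatrix}\varphi\\\psi\end{bmatrix}=R_1(S_1)(S_1+S_2)e_2-e_2,\qquad
\begin{bmatrix}u\\y\end{bmatrix}=\frac{S_1}{c_1}\begin{bmatrix}\varphi\\\psi\end{bmatrix}.
$$
Thus $\psi=v_1\varphi-1$, $u=\varphi+\delta_1\psi$ and $y=\bar\delta_1u+n_1\psi$. Since $K_1(S_1)=S_2$, formula \eqref{min} gives $\|u\|_2^2+n_1\|\psi\|_2^2=r$. Expanding the squares, we obtain
$$
\|y\|_2^2+n_1\|\varphi\|_2^2=r(|\delta_1|^2+n_1).
$$
The identity $\alpha_1^*S_1R_1(S_1)=\alpha_1^*$ gives $u-r\bar\delta_2+v_1^*(y-r)=0$, so $\tau(v_1^*y)=r\bar\delta_2$. Also $\tau(v_1\varphi)=1$, so $\|\varphi\|_2\ge1$. Using $\|v_1\|_2\le1$ and $n_1=r^2n_2$, we arrive at
\begin{equation}\label{J1}
\|y-r\bar\delta_2v_1\|_2^2\le r(|\delta_1|^2+n_1)-r^2(|\delta_2|^2+n_2)=\frac{c_2}{c_1^2}\left[(S_1)_{22}-(S_2)_{11}\right].
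\end{equation}
Repeat the computation for $\alpha_2(z)$ and $(\widetilde S_2,\widetilde S_1)$, with the two coordinates interchanged. It produces elements $\tilde u$, $\tilde\psi$ and $\tilde y=\overline{\tilde\delta_2}\tilde u+\tilde n_2\tilde\psi$ such that
\begin{equation}\label{J2}
\left\|\tilde y-\frac{\tilde c_1}{\tilde c_2}\overline{\tilde\delta_1}v_2\right\|_2^2\le\frac{\tilde c_1}{\tilde c_2^2}\left[(\widetilde S_2)_{11}-(\widetilde S_1)_{22}\right].
\end{equation}

The vectors $S_1e_2$ and $S_2e_1$ are $O(m)$. Hence the two brackets in \eqref{J1} and \eqref{J2} add up to $O(|h|m+|h|^2)=o(m^2)$. Both are nonnegative, so both left-hand sides are $o(m^2)$.

Pass to a subsequence along which $(n_1,\bar\delta_1,\bar\delta_2)/m\to(\beta_0,\beta_1,\beta_2)\ne0$. Note that $\tilde\delta_j=\delta_j+O(|h|)$, and that $\tilde n_2/n_1\to1$ by comparison of determinants. Since $\alpha_1^*S_1\alpha_1\to x_1^*x_1$, continuity of inversion gives $u\to v_1^*$ and $\psi\to v_1v_1^*-1$ in measure. Likewise $\tilde u\to v_2^*$ and $\tilde\psi\to v_2v_2^*-1$. Divide the operators on the left of \eqref{J1} and \eqref{J2} by $m$ and take limits in measure. We obtain \eqref{rigid}, a contradiction.
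\end{proof}

We can now state the main result.

\begin{theorem}\label{Main}
Let $a,b\in\mathrm{Log}^+(\tau)$ be $*$-free and nonscalar, and let $T=a+b$ or $T=ab$. Let $\sA$, $\sC$, $U$ be as in Section {\rm\ref{lin}}, and let $\Omega\subseteq U$ be the open set on which \eqref{fix} has a positive definite solution.
\begin{enumerate}
\item The restriction of $\mu_T$ to $U$ is $\rho\,\mathbf1_\Omega\,{\rm d}A$, where $\rho$ is the real analytic function \eqref{rho}. This function has at most two zeros, and has none unless both $a$ and $b$ satisfy quadratic equations.
\item Every atom of $\mu_T$ in $D$ belongs to the finite set $\sA$.
\item Suppose that $T=a+b$ and that neither {\rm(E1)} nor {\rm(E2)} holds, or that $T=ab$ and that at least one of $a,b$ is not a normal operator with spectrum in a circle or a line. Then $\mu_T$ is the sum of $\rho\,\mathbf1_\Omega\,{\rm d}A$ and finitely many point masses. In particular, it has no singular continuous part, and $\partial\Omega$ carries no mass other than atoms.
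\end{enumerate}
\end{theorem}

\begin{proof}
Let $z\in U\setminus\Omega$. Proposition \ref{Julia} and \eqref{cutoff}, with $p=g(z)$, give $\mu_T(B(z,r))=O(r^2)$. The singular part of a measure is carried by the points at which its symmetric derivative is infinite, so $\mu_T$ is absolutely continuous on $U$. If $z$ is also a Lebesgue density point of $U\setminus\Omega$, take $p(\zeta)=g(z)+c(\zeta-z)$. The two estimates of Proposition \ref{Julia} show that the integral in \eqref{cutoff} is $o(r^3)$. Hence the density vanishes almost everywhere on $U\setminus\Omega$. Together with Propositions \ref{Cauchy} and \ref{density}, this proves (1).

If $z\in D\setminus\sA$, Lemma \ref{limit} shows that $g_\varepsilon$ is bounded near $z$, uniformly for small $\varepsilon$. Thus $g_T$ is essentially bounded near $z$, and \eqref{cutoff} gives (2). Under the hypotheses of (3), $\CC\setminus U$ is finite by Section \ref{lin}.
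\end{proof}

\begin{remark}
For the sum, Lemma \ref{types} describes the complement of $\Omega$ as follows. A point $z\in U$ lies outside $\Omega$ if and only if there is a M\"obius transformation $\phi$ such that $\phi(a)$ and $(1/\phi)(z-b)$ are centered elements of $L^2$ and the product of their $L^2$-norms is at most one. For bounded resolvents, and with strict inequality, this is Lehner's sufficient condition for the invertibility of $z-a-b$ \cite{Leh}.
\end{remark}

The formula of \cite[Theorem 7.4]{BV} for the atoms extends to normal summands.

\begin{corollary}\label{atoms}
Suppose that $a$ and $b$ are normal and that neither {\rm(E1)} nor {\rm(E2)} holds. Then
$$
\mu_{a+b}(\{z\})=\max_{s+t=z}\big(\mu_a(\{s\})+\mu_b(\{t\})-1\big)_+,\quad z\in\CC.
$$
\end{corollary}

\begin{proof}
The inequality $\ge$ follows by intersecting eigenspaces. For the converse, we use the circle averages of $(\zeta-z)g(\zeta)$. It suffices to show that every sequence $z_n\to z$ in $U$ has a subsequence along which $(z_n-z)g(z_n)$ converges either to zero or to a number $\mu_a(\{s\})+\mu_b(\{t\})-1\ge0$ with $s+t=z$.

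We may assume that normalized admissible pairs $(S_1,S_2)$ at $z_n$ converge. If the limit is not of type (c), then $g(z_n)$ is bounded and we are done. Otherwise, translating $a$ and $b$, we may assume that $z=0$, that the row $\ell$ in (c) is $(1,0)$, and hence that $\mu_a(\{0\})+\mu_b(\{0\})\ge1$. Then
$$
\langle S_j\xi,\xi\rangle=c_j\left(|\xi_1-w_j\xi_2|^2+\eta_j^2|\xi_2|^2\right),
$$
where $w_j,\eta_j\to0$ and $c_j\to c_j^0>0$. The determinant of $S_1+S_2$ is comparable to $\kappa^2=|w_1-w_2|^2+\eta_1^2+\eta_2^2$.

We claim that $w_1=O(\kappa)$. Suppose that $\kappa=o(|w_1|)$ along a subsequence. Let $p=\ker a$, and let $\chi$ be the spectral projection of $|a|$ for $(\delta,\infty)$, where $\delta>0$. Write \eqref{adm} as $\langle(S_1+S_2)\xi,\xi\rangle\le\|S_1^{1/2}\alpha_1f\|_2^2$, and choose $f$ so that $\alpha_1f$ has the entries $\chi$ and $a^{-1}\chi-p/w_1$. In the limit we get
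$$
(c_1^0+c_2^0)\tau(\chi+p)^2\le c_1^0\tau(\chi+p),
$$
which is false for small $\delta$. The same argument, applied to $-b$ and $w_j-z_n$, gives $w_2-z_n=O(\kappa)$.

For pairs of type (a) we have
$$
E[R_jS_j]=(S_1+S_2)^{-1}S_j,\qquad E[R_j]\le(S_1+S_2)^{-1}.
$$
The same holds for type (b), with $R_j$ defined by the same formula as a matrix over $L^1$. Indeed, in the coordinates of Proposition \ref{Julia}, $E[R_1]=\diag(1,\|v_1\|_2^2)$ and $E[R_2]=\diag(\|v_2\|_2^2,1)$.

Put $a_1=a$, $a_2=z_n-b$ and $f_j=(|a_j-w_j|^2+\eta_j^2)^{-1}(a_j-w_j)^*$. The first column of $R_jS_j$ has the entries $a_jf_j$ and $f_j$. Hence $g(z_n)=\tau(f_2)$ and $\tau(a_1f_1)+\tau(a_2f_2)=1$, so that
$$
z_ng(z_n)=1-\tau(af_1)+\tau(bf_2).
$$
Moreover, $\|(a_j-w_j)f_j\|\le1$ and $\|f_j\|_2^2\le c_jE[R_j]_{22}=O(\kappa^{-2})$. By the claim, $af_1$ and $-bf_2$ are bounded in $L^2$. They converge in measure to $1-\ker a$ and $1-\ker b$, respectively. Thus $z_ng(z_n)\to\mu_a(\{0\})+\mu_b(\{0\})-1$.
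\end{proof}

For bounded operators the density is always present, even when $a$ and $b$ are quasinilpotent.

\begin{corollary}\label{nonempty}
If $a$ and $b$ are bounded and satisfy the hypotheses of Theorem {\rm\ref{Main}(3)}, then $\Omega\ne\varnothing$. Thus $\mu_T$ has a nonzero absolutely continuous part.
\end{corollary}

\begin{proof}
Suppose that $\Omega=\varnothing$. Fix $x,y\in\cA$, and put $F(z)=\tau(v_1x)\tau(v_2y)$ for $z\in U$, with $v_j$ as in Lemma \ref{types}(b). This function is bounded and does not depend on the scaling of $\ell_1,\ell_2$. In the notation of Proposition \ref{Julia},
$$
F(z+h)=k_1k_2^{-1}\tau(v_1'x)\tau(v_2'y),
$$
so $F$ is holomorphic by \eqref{tilde}, \eqref{two} and \eqref{quot}. Since $\CC\setminus U$ is finite, $F$ is constant.

For large $z$, take $\ell_2=(1,-s)$, and take $\ell_1=(1,t-z)$ for the sum or $\ell_1=(-t,z)$ for the product. The operators $(v_1,v_2)$ are then, respectively,
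$$
\left(\frac{s-a}{z-t-a},\frac{t-b}{z-s-b}\right),\qquad\left(\frac{a-s}{z-ta},\frac{z(b-t)}{z-sb}\right).
$$
The implicit function theorem at $1/z=0$ provides $s$ near $\tau(a)$ and $t$ near $\tau(b)$ for which both are centered. As $\|v_1\|_2\|v_2\|_2\to0$, the pair is admissible after rescaling $\ell_1$, and $F=0$. Since $x,y$ were arbitrary, $v_1$ or $v_2$ is zero. This contradicts the independence of the entries of the columns.
\end{proof}

\section{Operators with free real and imaginary parts}\label{sec:xy}

Let $x,y\in\mathrm{Log}^+(\tau)$ be free, self-adjoint and nonscalar, with distributions $\mu,\nu$ and Cauchy transforms $G_\mu,G_\nu$ on the upper half-plane $\CC^+$. Assume that at least one of $\mu,\nu$ is not supported on two points. For $a=x$, $b=iy$ and $T=x+iy$, the set $\sC$ is empty, and
$$
\sA=\{p+iq\colon\mu(\{p\})+\nu(\{q\})\ge1\}.
$$
Equation \eqref{fix} can then be expressed through $G_\mu$ and $G_\nu$ alone, as the method of \cite{JN} suggests.

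Translating $x$ and $y$, we may take $z=0$. The off-diagonal entries of $\Gamma_1$ are real and those of $\Gamma_2$ are purely imaginary, so \eqref{fix} forces $S_1+S_2$ to be diagonal. Normalize it to $\diag(1,r^2)$. Since $\Tr(\Gamma_jS_j)=1$, a solution has the form
$$
S_1=\begin{bmatrix}1-t&-k\\-\bar k&tr^2\end{bmatrix},\qquad
S_2=\begin{bmatrix}t&k\\\bar k&(1-t)r^2\end{bmatrix},
$$
with $0<t<1$ and $|k|^2<t(1-t)r^2$. For any matrices of this form, and apart from the normalizing factors of the columns, $\alpha_1^*S_1\alpha_1$ is $(1-t)|x-\omega_1|^2$ and $\alpha_2^*S_2\alpha_2$ is $t|y-\omega_2|^2$. Here $\omega_1,\omega_2\in\CC^+$ are determined by
$$
\Re\omega_1=\frac{\Re k}{1-t},\quad|\omega_1|^2=\frac{tr^2}{1-t},\qquad
\Re\omega_2=\frac{\Im k}{t},\quad|\omega_2|^2=\frac{(1-t)r^2}{t}.
$$

The $(1,2)$ and $(2,2)$ entries of the equation $\Gamma_1(S_1)=\diag(1,r^{-2})$ are
$$
\int_{\mathbb R}\frac{s\,{\rm d}\mu(s)}{|s-\omega_1|^2}=0,\qquad
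\int_{\mathbb R}\frac{{\rm d}\mu(s)}{|s-\omega_1|^2}=\frac t{|\omega_1|^2}.
$$
The $(1,1)$ entry follows from these, because $\Tr(\Gamma_1S_1)=1$. Together they are equivalent to $\omega_1G_\mu(\omega_1)=t$. Similarly, the equation for $\Gamma_2$ is equivalent to $\omega_2G_\nu(\omega_2)=1-t$. When both hold,
$$
|G_\mu(\omega_1)|^2=|G_\nu(\omega_2)|^2=\frac{t(1-t)}{r^2},\qquad
\Re G_\mu(\omega_1)-i\Re G_\nu(\omega_2)=\frac{\bar k}{r^2}=g(0).
$$
Conversely, these formulas recover $r$ and $k$ from $t,\omega_1,\omega_2$. Undoing the translation and applying Proposition \ref{Cauchy}, Theorem \ref{Main} and Corollary \ref{atoms}, we obtain the whole Brown measure.

\begin{prop}\label{xy}
A point $p+iq\notin\sA$ belongs to $\Omega$ if and only if there are $t\in(0,1)$ and $\omega_1,\omega_2\in\CC^+$ such that $G_1=G_\mu(\omega_1)$ and $G_2=G_\nu(\omega_2)$ satisfy
\begin{gather*}
(\omega_1-p)G_1=t,\qquad(\omega_2-q)G_2=1-t,\\
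(\Re G_1)^2+(\Re G_2)^2<|G_1|^2=|G_2|^2.
\end{gather*}
The triple $(t,\omega_1,\omega_2)$ is then unique. The Brown measure of $x+iy$ consists of the masses $\mu(\{p\})+\nu(\{q\})-1$ at the points $p+iq\in\sA$, and of the strictly positive, real analytic density
$$
\rho(p+iq)=\frac1{2\pi}\left(\frac{\partial\,\Re G_1}{\partial p}+\frac{\partial\,\Re G_2}{\partial q}\right)
$$
on $\Omega$.
\end{prop}

\begin{ex}
Let $x$ and $y$ have the standard Cauchy distribution, whose Cauchy transform is $(\omega+i)^{-1}$. Then $G_1=(1-t)/(p+i)$ and $G_2=t/(q+i)$. With $P=\sqrt{1+p^2}$ and $Q=\sqrt{1+q^2}$, the equality of the moduli gives $t=Q/(P+Q)$. The inequality becomes $p^2/P^2+q^2/Q^2<1$. Thus
$$
\Omega=\{p+iq\colon|pq|<1\},\qquad\rho=\frac1{2\pi}\nabla^2\log\left(\sqrt{1+p^2}+\sqrt{1+q^2}\right).
$$
The flux of $\nabla\log(P+Q)$ through each of the four branches of $\partial\Omega$ equals $\int_0^\infty(1+p^2)^{-1}{\rm d}p=\pi/2$, which confirms that $\rho$ has total mass one.
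\end{ex}

\begin{ex}
Let $\mu=\frac12(\delta_{-1}+\delta_1)$, and let $\nu$ be the free Poisson law of parameter one. The equations give $|G_1|^2=t(1-t)/(1-p^2)$ and $|G_2|^2=t/q$, so $1-t=(1-p^2)/q$. Then
$$
\Re G_1=\frac p{2(1-p^2)}-\frac pq,\qquad\Re G_2=\frac12-\frac{1-p^2}{2q^2},
$$
and
$$
\rho(p+iq)=\frac1{2\pi}\left(\frac{1+p^2}{2(1-p^2)^2}-\frac1q+\frac{1-p^2}{q^3}\right).
$$
This is the density found in \cite[Section 1.4]{LNSZ}. Here $\sA$ is empty, so Proposition \ref{xy} shows in addition that $\partial\Omega$ carries no mass.
\end{ex}

\section{No density in the exceptional cases}\label{neg}

The two families excluded from Theorem \ref{Main}(3) are exactly the pairs of bounded nonscalar operators for which $\mu_{a+b}$ is singular with respect to area. One implication is Corollary \ref{nonempty}, and the other is elementary. In case (E1), $a+b$ is an affine function of a sum of two free self-adjoint operators. Its Brown measure lies on a line and is described by \cite{BV,Bel}. In case (E2) we may subtract scalars and write $a=su_1$, $b=tu_2$, where $u_1,u_2$ are self-adjoint unitaries. Then
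$$
(a+b)^2=s^2+t^2+st(u_1u_2+u_2u_1)
$$
has its spectrum in a segment, so $\spec(a+b)$ has zero area. Brown measures of this kind are computed in \cite{BL,Zhou1}.

The set $\sC$ cannot be ignored for products either. If $a$ and $b$ are unitary, $\mu_{ab}$ lives on the unit circle, which is contained in $\sC$. Part (1) of Theorem \ref{Main} still applies off $\sC$. For instance, if $x,y$ are free, self-adjoint and nonscalar, and $\spec x$ has at least three points, then $\sC=\mathbb R\setminus\{0\}$, and the singular part of $\mu_{xy}$ is carried by the real line.

Finally, normality is needed in Corollary \ref{atoms}. If $a$ and $b$ are bounded, nonzero and nilpotent, its formula would give $\mu_{a+b}=\delta_0$, which Corollary \ref{nonempty} rules out. For general $a$ and $b$, Theorem \ref{Main}(3) confines the atoms to an explicit finite set and gives their total mass $1-\int_\Omega\rho\,{\rm d}A$. We do not have a closed formula for the individual masses.

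\end{document}
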